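\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[The kinetic limit of the KP-I equation]{The kinetic limit of the KP-I initial-value problem: a counterexample to the wave kinetic equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

We study small random solutions of the KP-I initial-value problem
\begin{equation}\label{kp}
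\begin{cases}
\partial_tu+\partial_x^3u-3\partial_x^{-1}\partial_y^2u+3\partial_x(u^2)=0;\\
u(0)=\phi,
\end{cases}
\end{equation}
for real $u$ on $\R^2_{x,y}\times\R_t$. (The function $6u(x,\sqrt3y,t)$ solves the equation as normalized in \cite{CIKS}.) We write $z=(x,y)$ and $\zeta=(\xi,\mu)$. The dispersion function is $\omega=\xi^3+3\mu^2/\xi$. In the coordinates $\zeta(a,b)=(a-b,b^2-a^2)$, $a\ne b$,
\[
\omega=4(a^3-b^3),\qquad V(a,b):=-\nabla\omega=(12ab,6(a+b)),\qquad d\zeta=2|a-b|\,da\,db.
\]
The three-wave resonances are the triples $\zeta(a,b)=\zeta(a,c)+\zeta(c,b)$.

Colliander, Ionescu, Kenig and Staffilani \cite{CIKS} showed that these resonances cause a logarithmic divergence in the natural bilinear estimate. They overcame it and solved \eqref{kp} locally in time for small data in $E\cap P$, where
\[
\|\phi\|_E=\|(1+|\xi|+|\mu/\xi|)\widehat\phi\|_{L^2},\qquad \|\phi\|_P=\|(y+i)\phi\|_{L^2}.
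\]
Global well-posedness in $E$ is due to Ionescu, Kenig and Tataru \cite{IKT}. See \cite{Gu,KSS} for the local theory in $H^{s,0}$, $s>1/2$, and \cite{HIT,DLP} for the asymptotics of small localized solutions. Here we consider data of small amplitude and very large norm, for which the resonances have a cumulative effect of order one.

Wave turbulence theory predicts that for Gaussian data of amplitude $\eps$ this effect is described, at times of order $\eps^{-2}$, by the wave kinetic equation. The prediction was proved for the cubic Schr\"odinger equation by Deng and Hani \cite{DH1,DH2}; see \cite{HSZ} for an inhomogeneous version with Wick nonlinearity. For three-wave systems there are derivations with added noise \cite{ST}, and derivations on times polynomially shorter than the kinetic time \cite{ACG,Ma}. The kinetic equation of KP-I is a standard example of the theory. It has a nontrivial collision term and infinitely many conservation laws \cite{ZS1,Za}, and Faou \cite{Fa} justified its linearization about an equilibrium in the presence of weak noise.

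We prove that the prediction is false for KP-I. Theorem \ref{main1} shows that the rescaled mass density has a deterministic limit for all kinetic times, with no noise or dissipation. Theorem \ref{main2} shows that this limit is not the one given by the wave kinetic equation. The data are Gaussian, with a smooth, compactly supported and arbitrarily small spectrum, and the kinetic equation has a global solution for them. To our knowledge neither statement was known. The closest analogue that we know is Uchiyama's result \cite{Uc} that the Broadwell equation is not the Boltzmann--Grad limit of the corresponding particle system.

Our results have limits. They concern spatially inhomogeneous data in the plane with small spectrum. We identify the limit of the mass density only, through a determinant, and we do not find a closed evolution equation for it.

\subsection{The counterexample}\label{count}
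The Fourier transform is unitary throughout. An \emph{amplitude} is a real function $\fa(Z,\zeta)\in C_c^\infty(\R^2\times\{\xi\neq0\})$ that is even in $\zeta$. Let $W$ be a real white noise on $\R^2$. For $\lambda>0$ and $L\gg1$ define
\begin{equation}\label{data}
\widehat{\phi_L}(\zeta)=\eps\int\fa(z/L,\zeta)e^{-iz\cdot\zeta}\,W(dz),\qquad \eps=\lambda L^{-1/2}.
\end{equation}
Then $\phi_L$ is a real Gaussian Schwartz function. Near $z=LZ$ it has spectral density $L^{-1}f_0(Z,\zeta)$, where $f_0=\lambda^2\fa^2$. Transport and collisions both act at times $t=LT$. With $Z=(X,Y)$, the wave kinetic equation is
\begin{equation}\label{wke}
\partial_Tf+V\cdot\nabla_Zf=36\pi\xi\int\delta(\omega-\omega_1-\omega_2)\,(\xi f_1f_2-\xi_1ff_2-\xi_2ff_1)\,d\zeta_1,
\end{equation}
where $\zeta=\zeta_1+\zeta_2$, $f_j=f(T,Z,\zeta_j)$, and $f(0)=f_0$. (Any other positive constant in place of $36\pi$ leads to the same conclusions.) It predicts that, as $L\to\infty$,
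\[
m_L(T,Z):=L\,u^2(LT,LZ)\quad\text{converges to}\quad m_{\rm kin}(T,Z):=\int f(T,Z,\zeta)\,d\zeta.
\]

We first solve \eqref{wke}. Let
\[
h_{T,Z}(k)=X-2kY+12k^2T.
\]
To a wave with position $Z$ and frequency $\zeta(a,b)$ at time $T$ we attach the points $p=(a,h_{T,Z}(a))$ and $q=(b,h_{T,Z}(b))$ of the plane. Along a ray $\dot Z=V(a,b)$ we have $\dot h(k)=12(k-a)(k-b)$, so $p$ and $q$ are constant. Also $dZ\,d\zeta=dp\,dq$. Put $N(T;p,q)=f/|a-b|$, a symmetric function of $p,q$. On the resonant set $|\partial_{\mu_1}(\omega-\omega_1-\omega_2)|=6|\xi|$, so \eqref{wke} becomes
\[
\partial_TN(p,q)=12\pi\int|(c-a)(c-b)|\,\big[N(p,r)N(r,q)-N(p,q)\big(\pm N(p,r)\pm N(r,q)\big)\big]\,dc.
\]
Here $r=(c,h_{T,Z}(c))$, and the signs depend only on the order of $a,b,c$. Let $T_r$ be the time at which the parabola passes through $p,q,r$. Since $dr=12|(c-a)(c-b)|\,dT\,dc$, the equation reads
\begin{equation}\label{mild}
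\begin{split}
N(T;p,q)&=e^{-\Gamma(T)}N_0(p,q)+\pi\int_{0<T_r<T}e^{\Gamma(T_r)-\Gamma(T)}N(T_r;p,r)N(T_r;r,q)\,dr,\\
\Gamma(T)&=\pi\int_{0<T_r<T}\big(\pm N(T_r;p,r)\pm N(T_r;r,q)\big)\,dr.
\end{split}
\end{equation}
The function $N_0$ has size $\lambda^2$ and is supported in $O\times O$ for some compact $O$. For small $\lambda$, \eqref{mild} is therefore a contraction, in the supremum norm, on the functions $0\le N\le2\sup N_0$ supported in $[0,\infty)\times O\times O$. This gives a global solution, with $|\Gamma|\le1$. By Gronwall's inequality it is the only bounded solution with compact support in $(p,q)$.

Let $p_j=(j,j^3)$ for $j=1,2,3,4$, and let $O_j$ be the open disc of radius $1/100$ about $p_j$. We call $\fa$ a \emph{three-beam amplitude} if $N_0$ is supported in the union of the sets $O_i\times O_j$ and $O_j\times O_i$ with
\[
(i,j)\in\{(1,2),(1,3),(2,4)\},
\]
and is positive at the three corresponding points $(p_i,p_j)$. At $T=0$ the line through $p$ and $q$ has slope $-2Y$. So the beams start near $Y=-7/2$, $-13/2$ and $-14$, in the interiors of the strips
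\begin{equation}\label{strips}
Y\in\mathcal I_{12}=[-5,0],\qquad Y\in\mathcal I_{13}=[-10,-5],\qquad Y\in\mathcal I_{24}=[-20,-10].
\end{equation}
The parabola passes through $p_i,p_j,p_l$ at time $(i+j+l)/12$. Using \eqref{mild} with $r$ near $p_1$, we get $N\ge c\lambda^4$ near $(p_2,p_3)$ for $T\ge3/5$. Using it again with $r$ near $p_2$, we get $N\geq c\lambda^6$ near $(p_3,p_4)$ for $T\ge1$. Thus \eqref{wke} produces a beam with velocity near $V(4,3)$, which persists forever.

To observe this beam, let
\[
\mathcal K=\{(T,TV(a,b)):T>0,\ 5/2<b<7/2<a\}.
\]
Fix $0\le\varphi\in C_c^\infty(\mathcal K)$ with $\varphi(1,V(4,3))>0$, and put $\varphi_\kappa(T,Z)=\kappa^{-1}\varphi(T/\kappa,Z/\kappa)$. Since $f\,dZ\,d\zeta=|a-b|N\,dp\,dq$, we have proved that
\begin{equation}\label{lower}
\liminf_{\kappa\to\infty}\int\varphi_\kappa\,m_{\rm kin}\,dT\,dZ\ge c\lambda^6>0.
\end{equation}
We will show that the solution of \eqref{kp} contains no such beam.

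\subsection{The main theorems}
Let $E^\infty$ be the space of real $\phi$ with $\partial_x^n\phi\in E$ for all $n\geq0$. By \cite[Theorem 1.1]{IKT}, for $\phi\in E^\infty$ the problem \eqref{kp} has a unique solution $u\in C(\R:E^\infty)$, and its $L^2$ norm is conserved. This defines $m_L$ for the data \eqref{data}. Let $\Box=3\partial_Y^2-\partial_X\partial_T$.

\begin{theorem}\label{main1}
For every amplitude $\fa$ there is $\lambda_0>0$ with the following property. If $0<\lambda\le\lambda_0$, there is a bounded deterministic function $\ell_\infty$ on $\R^3$ such that $m=\frac23\Box\ell_\infty$ is a nonnegative measure and
\[
\lim_{L\to\infty}\EE\Big|\int\psi\,m_L\,dT\,dZ-\int\psi\,dm\Big|=0\qquad\text{for every }\psi\in C_c^\infty(\R^3).
\]
The function $\ell_\infty$ is given by \eqref{linf} below.
\end{theorem}

\begin{theorem}\label{main2}
Let $\fa$ be a three-beam amplitude and let $\lambda>0$ be sufficiently small. Then
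\[
\lim_{\kappa\to\infty}\int\varphi_\kappa\,dm=0.
\]
Hence, by \eqref{lower}, for every sufficiently large fixed $\kappa$,
\[
\lim_{L\to\infty}\EE\int\varphi_\kappa\,m_L\,dT\,dZ<\int\varphi_\kappa\,m_{\rm kin}\,dT\,dZ.
\]
In particular, the wave kinetic equation \eqref{wke} is not the kinetic limit of \eqref{kp}.
\end{theorem}

The following explanation is not used in the proof. The beam $(3,4)$ arises from two chains of collisions: $123$ followed by $234$, and $124$ followed by $134$. Equation \eqref{wke} adds their intensities. However, both chains involve the same three incoming waves, so their amplitudes interfere, and they cancel. This is related to the vanishing of the four-wave amplitude of KP-I \cite{ZS2}.

The proof uses the Lax pair of Dryuma \cite{Dr}, the dressing method \cite{ZSh}, and the triangular factorization of the scattering operator introduced by Manakov \cite{Man} and studied by Zhou \cite{Zh}. For determinant formulas for KP see \cite{PS}. Our data are far too large for the usual smallness conditions, since $\|\phi_L\|_{L^2}^2\sim\lambda^2L$. We show that the scattering operator is nevertheless close to the identity in operator norm, and that this suffices for a determinant formula at all times. The norm bound combines a matrix concentration inequality of Bandeira, Boedihardjo and van Handel \cite{BBH} with Davie's form \cite{Da} of Lyons' rough path estimate \cite{Ly}, in the spirit of \cite{CD}.

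Section \ref{spaces} introduces the spaces of operators and their basic properties. Section \ref{detsec} contains the determinant formula, which is deterministic. In section \ref{proofs} we deduce both theorems from three statements, \eqref{BIG1}--\eqref{BIG3}, about the random scattering operator. After the preliminary estimates of section \ref{prelim}, we prove \eqref{BIG1} in section \ref{dyadic}, and \eqref{BIG2} and \eqref{BIG3} in section \ref{approx}.

\section{The operator spaces}\label{spaces}

Operators act on $L^2(\R_x)$. We write $D=-i\partial_x$, $\|B\|$ for the operator norm, $\|B\|_p$ for the norm of the Schatten class $S_p$, and $\widehat B(a,b)$ for the kernel of $B$ on the Fourier side. For an interval $J$ let $Q_J=\one_J(D)$. Let $\Delta_\pm$ be the orthogonal projections of $S_2$ which restrict $\widehat B$ to $\pm(a-b)>0$.

We use two classical facts from \cite{GK}. First, $\Delta_\pm$ are bounded in the norm of $S_p$ for $1<p<\infty$. Second, if the kernel of $B\in S_2$ is supported on one side of the diagonal, in space or in frequency, then $B$ is quasinilpotent. Thus $(1+B)^{-1}-1$ has the same support property and $\det_2(1+B)=1$.

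Let $\mathcal P$ be the Banach space of real functions on $\R^2$ with norm
\[
\|u\|_{\mathcal P}=\|u\|_{L^1_yL^\infty_x}+\||D|^{-1/2}u\|_{L^2}.
\]
For $u\in\mathcal P$ and an interval $I$, put $A(y)=e^{iyD^2}u(\cdot,y)e^{-iyD^2}$ and $A_I=\int_IA(y)\,dy$. Then
\begin{equation}\label{hs}
\widehat{A_I}(a,b)=\widehat{\one_Iu}(\zeta(a,b)),\qquad \|A_I\|_2^2=\tfrac12\||D|^{-1/2}\one_I(y)u\|_{L^2}^2.
\end{equation}
(The second identity is dual to the bilinear identity of \cite{OT}.) Let $U(y,y')$ be the unitary propagator of $\partial_yU=iA(y)U$. We write $U_I=U(\sup I,\inf I)$, and call $S=S(u)=U_\R$ the scattering operator. Using \eqref{hs} for the innermost integral in the Dyson series, we see that $u\mapsto U_I-1$ is analytic from $\mathcal P$ to $S_2$ and
\begin{equation}\label{dyson}
\|U_I-1\|_2\le e^{\|u\|_{\mathcal P}}\|\one_I(y)u\|_{\mathcal P}.
\end{equation}

Assume $\|S-1\|<1$. By a contraction in $S_2$ there is a unique $R_+\in1+S_2$ with
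\begin{equation}\label{fac1}
R_+-1=-\Delta_+\big((S-1)R_+\big).
\end{equation}
Put $R_-=SR_+$. Then $R_\pm-1\in\Delta_\pm S_2$, so $R_+$ raises frequencies and $R_-$ lowers them. Both are invertible, and
\begin{equation}\label{fac2}
R_-^{-1}=R_+^{-1}S^*,\qquad R_+^{-1}-1=-\Delta_+\big(R_+^{-1}(S^*-1)\big).
\end{equation}
We define the self-adjoint operator
\[
F=F(u)=(R_+^*R_+)^{-1}-1=(R_-^*R_-)^{-1}-1\in S_2.
\]

For self-adjoint $B\in S_2$ with $1+B>0$ let
\[
\Lambda(B)=\log{\det}_2(1+B)=\tr[\log(1+B)-B],\qquad \Upsilon(B)=\tr\gamma(B),
\]
where $\gamma(s)=\max(s^2,s^2/(1+s)^2)$.

\begin{lemma}\label{lip}
Suppose that each of $B,B'$ is a compression $QFQ$ by an orthogonal projection, or a sum of two compressions to orthogonal subspaces. Then
\[
\Upsilon(B)\le\Upsilon(F),\qquad|\Lambda(B)|\le\Upsilon(F),\qquad|\Lambda(B)-\Lambda(B')|\le\Upsilon(F)^{1/2}\|B-B'\|_2.
\]
\end{lemma}

\begin{proof}
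The function $\gamma$ is convex on $(-1,\infty)$. Jensen's inequality in an eigenbasis of $B$ gives the first bound. By convexity of $\Upsilon$ it persists for $B_s=B+s(B'-B)$, $0\le s\le1$. Since $\frac d{ds}\Lambda(B_s)=\tr[((1+B_s)^{-1}-1)(B'-B)]$, the third bound follows. The second is the case $B'=0$.
\end{proof}

For $(t,x,y)\in\R^3$ define the orthogonal projection
\[
\Pi_{t,z}=e^{-i\theta(D)}\one_{(0,\infty)}e^{i\theta(D)},\qquad\theta(k)=kx-k^2y+4k^3t,
\]
where $\one_{(0,\infty)}$ acts by multiplication.

We now consider random operators depending on $L$. We write $B\approx B'$ if $L^{-1/2}\|B-B'\|_2\to0$ in probability. For $g\in L^2(\R^2_{k,w})$, let $\Op(g)$ be the Weyl quantization of $g(D,x/L)$:
\[
\widehat{\Op(g)}(a,b)=\frac L{2\pi}\int g\Big(\frac{a+b}2,w\Big)e^{-iLw(a-b)}\,dw,\qquad\|\Op(g)\|_2^2=\frac L{2\pi}\|g\|_{L^2}^2.
\]
We use the standard semiclassical calculus \cite{Zw}. For $g_j\in C_c^\infty$ the operators $\Op(g_j)$ are uniformly bounded, and
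\[
\Op(g_1)\Op(g_2)\approx\Op(g_1g_2),\qquad\tr\big(\Op(g_1)\cdots\Op(g_n)\big)=\frac L{2\pi}\int g_1\cdots g_n+O(1).
\]
For $g\in L^2$, multiplying $\Op(g)$ on either side by a bounded piecewise continuous function of $D$, or of $x/L$, multiplies the symbol by that function, modulo $\approx$. For a real polynomial $\Theta$, conjugation by $e^{iL\Theta(D)}$ replaces $g$ by $g(k,w+\Theta'(k))$, modulo $\approx$. In particular,
\begin{equation}\label{egorov}
\Pi_{LT,LZ}\Op(g)\approx\Op(\one_{\{w>h_{T,Z}(k)\}}g),\qquad Q_J\Op(g)\approx\Op(\one_J(k)g)\approx\Op(g)Q_J.
\end{equation}

Define $\widehat\GG(a,b)=|2(a-b)|^{1/2}\widehat W(\zeta(a,b))$. This is a Hermitian white noise, that is, $\EE\,\widehat\GG(a,b)\widehat\GG(a',b')=\delta(a-b')\delta(b-a')$. For $B,B'\in S_2$ the operator $B\GG B'$ is well defined, and $\EE\|B\GG B'\|_2^2=\|B\|_2^2\|B'\|_2^2$. A \emph{polynomial} is a finite linear combination of nonempty products of operators
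\[
\Op(g)\qquad\text{and}\qquad L^{-1/2}\Op(g)\,\GG\,\Op(g'),\qquad g,g'\in C_c^\infty(\R^2).
\]
The operator norm of a polynomial is bounded in probability, by Lemma \ref{gauss} below (whose proof is independent of this section). Let $\fC$ be the space of families $B$ such that for every $\eta>0$ there is a polynomial $B_1$ with
\[
\limsup_{L\to\infty}\PP\big(\|B-B_1\|_2>\eta\sqrt L\big)\le\eta.
\]
This space is closed under adjoints and under approximation in the same sense. It contains $\Op(g)$ for every $g\in L^2$.

\begin{lemma}\label{class}
Let $B,B'\in\fC$.

(a) The quantity $L^{-1}\tr(BB')$ converges in probability to a constant.

(b) If $B$ is self-adjoint and $\psi$ is Lipschitz, differentiable at $0$, with $\psi(0)=0$, then $\psi(B)\in\fC$.

(c) We have $BB'\in\fC$ if $\|B\|$ is bounded in probability, or if $L^{-1/8}\|B\|_8$ and $L^{-1/4}\|B'\|_4$ are.

(d) The operators $Q_JB$, $\Pi_{LT,LZ}B$ and $\Delta_\pm B$ belong to $\fC$.
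\end{lemma}

\begin{proof}
Part (a) for polynomials is the usual genus expansion \cite{Vo,MS}. For a product with $2n$ factors $\GG$, Wick's formula writes the expected trace as a sum over pairings. Each pairing contributes $L^{-n}$ times a product of traces of products of operators $\Op(g)$, one trace for each face. Noncrossing pairings have $n+1$ faces, and the others have at most $n-1$. So $L^{-1}\EE\tr$ converges. The same expansion for a product of two traces shows that the variance of the trace is bounded. The general case follows by approximation and the Cauchy--Schwarz inequality.

For (b), approximate $B$ by a self-adjoint polynomial $B_1$ and use $\|\psi(B)-\psi(B_1)\|_2\le\|\psi'\|_\infty\|B-B_1\|_2$. Then approximate $\psi(s)/s$ uniformly by a polynomial in $s$ on a large bounded interval.

For (c) with $\|B\|$ bounded, write $BB'-B_1B_1'=B(B'-B_1')+(B-B_1)B_1'$, and choose first $B_1'$ and then $B_1$. In the other case we may assume that $B$ is self-adjoint. Its truncation $B_M$ at height $M$ is in $\fC$ by (b), and $\|(B-B_M)B'\|_2\le M^{-1}\|B\|_8^2\|B'\|_4$.

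In (d) we may assume that $B$ is a polynomial. Then
\begin{equation}\label{compact}
B\approx\Op(\chi)B\approx B\Op(\chi)
\end{equation}
for $\chi\in C_c^\infty$ equal to $1$ on a large set. The first two claims follow from \eqref{egorov}.

For the third, Wick's formula gives $\EE B\approx\Op(g)$ for some $g$. Moreover $\Delta_\pm\Op(g)=\Op(g_\pm)$, where $g_\pm\in L^2$ are the Riesz projections of $g$ in $w$. Let $B^\circ=B-\EE B$. We have $B^\circ\approx Q_JB^\circ Q_J$ for a bounded interval $J$, which we divide into equal consecutive intervals $J_1,\dots,J_n$. Consider the Wick expansion of
\[
\EE\tr\big(Q_{J_i}B^\circ Q_{J_i}B^{\circ*}\big).
\]
Every pairing that occurs joins $B$ to $B^*$. If it is noncrossing, the two projections therefore lie in different faces. Each of these faces has trace $O(L/n)$, since $\|Q_{J_i}\Op(g)\|_2^2\lesssim L/n$. Thus
\[
\limsup_{L\to\infty}L^{-1}\EE\Big\|\sum_iQ_{J_i}B^\circ Q_{J_i}\Big\|_2^2\lesssim1/n.
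\]
So $\Delta_+B^\circ$ is approximated by $\sum_{i>j}Q_{J_i}B^\circ Q_{J_j}\in\fC$. Finally, $\Delta_-=1-\Delta_+$.
\end{proof}

\section{The determinant formula}\label{detsec}

In this section the norms of $\phi$ are unrestricted. Smallness is required only of $S-1$, and only in operator norm.

\begin{proposition}\label{detprop}
Assume $\phi\in E^\infty\cap P$ and $\|S(s\phi)-1\|<1$ for $0\le s\le1$. Let $F=F(\phi)$ and $\ell(t,z)=\Lambda(\Pi_{t,z}F\Pi_{t,z})$. Then the solution of \eqref{kp} satisfies, in the sense of distributions on $\R^3$,
\begin{equation}\label{hirota}
3u^2=2(3\partial_y^2-\partial_x\partial_t-\partial_x^4)\ell.
\end{equation}
\end{proposition}

\begin{lemma}\label{evol}
If $\phi\in E^\infty\cap P$, then $u\in C(\R:\mathcal P)$ and
\[
S(u(t))=e^{4itD^3}S(\phi)e^{-4itD^3}.
\]
\end{lemma}

\begin{proof}
Let $v=\partial_x^{-1}\partial_yu$. For bounded Lipschitz weights $\rho(y)$ we have $\frac d{dt}\int\rho^2u^2=-12\int\rho\rho'uv$. Hence $\|u(t)\|_P$ is locally bounded. We also have
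\[
\|u\|_{L^1_yL^\infty_x}\lesssim\|u\|_P^{3/4}\|\partial_x^2u\|_{L^2}^{1/4},\qquad\||D|^{-1/2}u\|_{L^2}^2\le2\|yu\|_{L^2}\|v\|_{L^2}.
\]
The second bound is Heisenberg's inequality in $y$ for each fixed $\xi$. Applied to differences, these bounds give $u\in C(\R:\mathcal P)$.

Let $u^\eta,v^\eta$ be mollifications in $y$ at scale $\eta$. Then $u^\eta$ solves the equation with the error $e^\eta=3\partial_x((u^\eta)^2-(u^2)^\eta)$. This error tends to $0$ in $L^1_yL^\infty_x$, locally uniformly in $t$. The operators
\[
H=\partial_x^2+u^\eta,\qquad B=-4\partial_x^3-6u^\eta\partial_x-3u^\eta_x+3iv^\eta
\]
satisfy $iH_t-B_y+i[H,B]=ie^\eta$. Hence the propagator $\mathcal U=\mathcal U(y_1,y_0)$ of $\partial_y\mathcal U=iH\mathcal U$ satisfies, on $H^\infty(\R)$,
\[
\partial_t\mathcal U=B(y_1)\mathcal U-\mathcal UB(y_0)+i\int_{y_0}^{y_1}\mathcal U(y_1,y)e^\eta(y)\mathcal U(y,y_0)\,dy.
\]
The operator $B(y)-4iD^3$ is skew-symmetric. Its norm from $H^1$ to $L^2$ tends to $0$ as $|y|\to\infty$, and is bounded locally uniformly in $t$. Now conjugate by the free evolutions in $y$ and $t$, pair with two functions in $H^\infty(\R)$, and integrate in $t$. Letting $y_0\to-\infty$, $y_1\to\infty$, and then $\eta\to0$ proves the formula.
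\end{proof}

To state the next lemma, let $B(y)$ be a bounded family in $S_2$ and let $\psi\in C_c^\infty(\R^2)$. Using the kernel in physical space, define
\[
g_B(s)=\int B(y)(x-s/2,x+s/2)\,\psi_x(x,y)\,dx\,dy\in L^2(\R).
\]
In the coordinates $(x,s)$, the kernel of $\mathcal LB:=i\partial_yB-[D^2,B]$ is $(i\partial_y-2\partial_x\partial_s)B$. Thus
\begin{equation}\label{jump}
2g_B'(s)=\int(\mathcal LB)(y)(x-s/2,x+s/2)\,\psi\,dx\,dy\qquad\text{modulo }L^2(\R).
\end{equation}
For $F(y)=e^{-iyD^2}Fe^{iyD^2}$ we have $\mathcal LF=0$, so $g_F\in H^1(\R)$. We define a distribution $u_{\rm lin}$ by $\langle u_{\rm lin},\psi\rangle=2g_F(0)$. It depends continuously on $F\in S_2$, and equals $-2\partial_x[F(y)(x,x)]$ when $\widehat F\in C_c^\infty$.

\begin{lemma}\label{static}
Let $u$ belong to the connected component of $0$ in the open set $\{u\in\mathcal P:\|S(u)-1\|<1\}$, and let $F=F(u)$. Then
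\[
u=u_{\rm lin}+2\partial_x^2\Lambda\big(\one_{(x,\infty)}F(y)\one_{(x,\infty)}\big).
\]
\end{lemma}

\begin{proof}
Let $\mathcal N\subset S_2$ be the closed subspace of operators whose kernel $B(x,x')$ is supported in $x'\ge x$. Equivalently, $b\mapsto\widehat B(b+\xi,b)$ lies in the Hardy space of the upper half-plane for almost every $\xi$. Define
\[
1+K(y)=e^{-iyD^2}U(y,-\infty)R_+e^{iyD^2}.
\]
We claim that $K(y)\in\mathcal N$. Since $K(y)$ is real-analytic in $u$, it suffices to prove this when $\|u\|_{\mathcal P}$ is small.

The operator $U(y,-\infty)R_+$ tends to $R_+$ as $y\to-\infty$ and to $R_-$ as $y\to+\infty$. Hence
\begin{gather*}
K(y)=i\Delta_-\int_{-\infty}^yM(y,y')\,dy'-i\Delta_+\int_y^\infty M(y,y')\,dy',\\
M(y,y')=e^{-i(y-y')D^2}u(y')(1+K(y'))e^{i(y-y')D^2}.
\end{gather*}
For small $u$ this is a contraction in $L^\infty_yS_2$. The conjugation multiplies $\widehat B(b+\xi,b)$ by $e^{-i(y-y')(\xi^2+2b\xi)}$, and in both integrals $(y-y')\xi<0$. So this factor is bounded and holomorphic for $\operatorname{Im}b>0$. Multiplication by $u(y')$ preserves $\mathcal N$. The term without $K$ is, for each $\xi$, the Fourier transform in $b$ of an $L^2$ function on a half-line, and it also lies in $\mathcal N$. This proves the claim.

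It follows that $(1+K)^{-1}=1+\widetilde K$ with $\widetilde K(y)\in\mathcal N$, and
\[
1+F(y)=(1+\widetilde K)(1+\widetilde K)^*,\qquad\mathcal L\widetilde K=(1+\widetilde K)u.
\]
Let $\Pi=\one_{(x,\infty)}$. Since $\Pi\widetilde K=\Pi\widetilde K\Pi$, we have $1+\Pi F(y)\Pi=(1+\Pi\widetilde K)(1+\Pi\widetilde K)^*$. Both factors have regularized determinant $1$. The product rule for $\det_2$ gives
\begin{equation}\label{ellK}
\Lambda(\Pi F(y)\Pi)=-\|\Pi\widetilde K\|_2^2=-\int_x^\infty\rho(x',y)\,dx',
\end{equation}
where $\rho(x,y)=\int|\widetilde K(y)(x,x')|^2\,dx'$.

By \eqref{jump}, $2g_{\widetilde K}'=\delta\cdot\int u\psi$ modulo $L^2$. As $g_{\widetilde K}=0$ for $s<0$, we get $g_{\widetilde K}(0+)=\frac12\int u\psi$. For $s>0$ we have $g_F=g_{\widetilde K}+g_{\widetilde K\widetilde K^*}$. The last function is continuous, with value $\int\rho\psi_x$ at $0$. Letting $s\downarrow0$ gives $u_{\rm lin}=u-2\rho_x$, which is the assertion.
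\end{proof}

\begin{proof}[Proof of Proposition \ref{detprop}]
By Lemma \ref{evol}, the segment from $0$ to $\phi$ and the trajectory $u(t)$ both lie in the component of Lemma \ref{static}. The projections $\Delta_\pm$ commute with conjugation by $e^{4itD^3}$, so $F(u(t))=e^{4itD^3}Fe^{-4itD^3}$. Thus
\[
u=u_{\rm lin}(t)+2\partial_x^2\ell.
\]
If $\widehat F\in C_c^\infty$, then $u_{\rm lin}$ is a superposition of the plane waves $e^{i(\theta(a)-\theta(b))}$. By density, $u_{\rm lin}$ solves $(\partial_x\partial_t+\partial_x^4-3\partial_y^2)u_{\rm lin}=0$ in general. Differentiating \eqref{kp} in $x$, we find that $\partial_x^2$ annihilates the difference of the two sides of \eqref{hirota}.

Pair this difference with $\psi(t,x-x_0,y)$ for a test function $\psi$. The result is affine in $x_0$. It tends to $0$ as $x_0\to+\infty$, because $u\in L^\infty_tL^2$, $|\ell|\le\Upsilon(F)$, and $\ell\to0$ as $x\to+\infty$ by \eqref{ellK}. So it vanishes.
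\end{proof}

\section{Proof of Theorems \ref{main1} and \ref{main2}}\label{proofs}

From now on constants may depend on $\fa$, $\lambda$ is small and fixed, and $L$ is large. We say that an event is \emph{overwhelming} if its complement has probability $O(L^{-n})$ for every $n$. Let
\[
\|B\|_*=\|B\|+L^{-1/2}\|B\|_2.
\]
Let $Q_1,Q_2,Q_3,Q_4$ be the frequency projections to the intervals $(-\infty,\frac32)$, $(\frac32,\frac52)$, $(\frac52,\frac72)$, $(\frac72,\infty)$. We assume in this section the following statements about $S=S(\phi_L)$.

$\bullet$ On an overwhelming event,
\begin{equation}\label{BIG1}
\|S(s\phi_L)-1\|_*\le C\lambda\qquad\text{for all }s\in[0,1].
\end{equation}

$\bullet$ For every amplitude,
\begin{equation}\label{BIG2}
S-1\in\fC.
\end{equation}

$\bullet$ For a three-beam amplitude,
\begin{equation}\label{BIG3}
Q_3SQ_4\approx0.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main1}]
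Since $\int m_L\,dZ=L^{-1}\|\phi_L\|_{L^2}^2$ has bounded second moment, we may disregard the complement of the event in \eqref{BIG1}. There we set $R_\pm=1$ and $F=0$.

On the event, $\|S-1\|_p\le C\lambda L^{1/p}$ for $p\ge2$. Choose $\lambda_0$ so small that the Neumann series for \eqref{fac1} and \eqref{fac2} converge geometrically in $S_p$ for $2\le p\le10$. Their terms lie in $\fC$, by \eqref{BIG2} and Lemma \ref{class} (c), (d). Thus each of the four operators $R\in\{R_\pm,R_\pm^{-1}\}$ satisfies
\begin{equation}\label{Rb}
R-1\in\fC,\qquad\|R-1\|_p\le CL^{1/p}\quad(2\le p\le10).
\end{equation}
Hence $F\in\fC$, by Lemma \ref{class} (c), and
\[
\Upsilon(F)\le\|F\|_2^2+\|R_+^*R_+-1\|_2^2\le CL.
\]

Let $B$ be the compression of $F$ by $\Pi_{LT,LZ}$ or by $Q_J$. Then $B\in\fC$. Let $\psi(s)=s^{-1}\log(1+s)-1$ and $\psi_\eta(s)=\psi(\max(s,\eta-1))$. We have $|s\psi(s)-s\psi_\eta(s)|\le C\eta\gamma(s)$, so
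\[
|\Lambda(B)-\tr(B\psi_\eta(B))|\le C\eta L.
\]
By Lemma \ref{class} (a), (b), it follows that $L^{-1}\Lambda(B)$ converges in probability to a constant. We define
\begin{equation}\label{linf}
\ell_\infty(T,Z)=\lim_{L\to\infty}\frac{\Lambda(\Pi_{LT,LZ}F\Pi_{LT,LZ})}L,\qquad \ell_{\rm out}(b,a)=\lim_{L\to\infty}\frac{\Lambda(Q_{(b,a)}FQ_{(b,a)})}L.
\end{equation}
The quotients are uniformly bounded, by Lemma \ref{lip}. Proposition \ref{detprop} gives
\[
m_L=\tfrac23(\Box-L^{-2}\partial_X^4)\big[L^{-1}\ell(LT,LZ)\big].
\]
The theorem follows by dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $(T,Z)\in\mathcal K$, with $Z=TV(a,b)$ and $b<a$. Then $h_{\kappa T,\kappa Z}(k)=12\kappa T(k-a)(k-b)$. So the indicator of $\{w>h_{\kappa T,\kappa Z}(k)\}$ tends to $\one_{(b,a)}(k)$ almost everywhere as $\kappa\to\infty$. Approximate $F$ by a polynomial and use \eqref{compact} and \eqref{egorov}. For each $\eta>0$ and all large $\kappa$ we get
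\[
\limsup_{L\to\infty}\PP\big(\|(\Pi_{\kappa LT,\kappa LZ}-Q_{(b,a)})F\|_2>\eta\sqrt L\big)\le\eta.
\]
By Lemma \ref{lip}, $\ell_\infty(\kappa T,\kappa Z)\to\ell_{\rm out}(b,a)$. Therefore
\begin{equation}\label{late}
\lim_{\kappa\to\infty}\int\varphi_\kappa\,dm=\frac23\int\Box\varphi\cdot\ell_{\rm out}(b,a)\,dT\,dZ,
\end{equation}
where $a,b$ are regarded as functions on $\mathcal K$.

We show next that $Q_3FQ_4\approx0$. Operators that raise frequencies preserve the range of $Q_4$. Thus
\[
Q_3FQ_4=Q_3R_-^{-1}Q_4(R_-^{-1})^*Q_4,\qquad Q_3R_-Q_4=Q_3SQ_4R_+Q_4.
\]
The ranges of $Q_3$ and $Q_4$ are adjacent in frequency. Inverting the $2\times2$ triangular block of $R_-$ gives $Q_3R_-^{-1}Q_4=-Q_3R_-^{-1}Q_3R_-Q_4R_-^{-1}Q_4$. Hence
\[
Q_3FQ_4=-Q_3R_-^{-1}\,(Q_3SQ_4)\,R_+Q_4R_-^{-1}Q_4(R_-^{-1})^*Q_4.
\]
By \eqref{BIG3} and $\|S\|=1$, we have $L^{-1/p}\|Q_3SQ_4\|_p\to0$ in probability for all $p\in[2,\infty)$. Write each of the four factors $R$ as $1+(R-1)$. H\"older's inequality and \eqref{Rb} now give $Q_3FQ_4\approx0$.

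For $5/2<b<7/2<a$, Lemma \ref{lip} then yields
\[
\ell_{\rm out}(b,a)=\ell_{\rm out}(b,7/2)+\ell_{\rm out}(7/2,a).
\]
It remains to see that $\Box$ annihilates, on $\mathcal K$, every bounded Borel function of $a$ alone or of $b$ alone. It suffices to check this for $\one_{\{a>k\}}$ with $k>7/2$, and for $\one_{\{b<k\}}$ with $k<7/2$. On $\mathcal K$ each of these equals the indicator of $\{X-2kY+12k^2T<0\}$. Any function of $X-2kY+12k^2T$ is annihilated by $\Box$, because $3(2k)^2=12k^2$. So the right-hand side of \eqref{late} vanishes.
\end{proof}

\section{Preliminary estimates}\label{prelim}

Let $G=\int G(z)\,W(dz)$ be a centered Gaussian element of $S_2$. Define
\[
\sigma^2=\|\EE G^*G\|+\|\EE GG^*\|,\qquad \nu=\sup_{\|g\|_{L^2}=1}\Big\|\int G(z)g(z)\,dz\Big\|_2.
\]
For Gaussian $d\times d$ matrices, \cite[Theorem 1.2]{BBH} and self-adjoint dilation give
\begin{equation}\label{bbh}
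\EE\|G\|\le C\sigma+C(\sigma\nu)^{1/2}(\log 2d)^{3/4}.
\end{equation}
The absence of a logarithm in the first term is what allows us to keep $\lambda$ fixed.

\begin{lemma}\label{gauss}
If $\EE\|G\|_2^2\le L^{10}$, then on an overwhelming event
\[
\|G\|_*\le C\big(\sigma+L^{-1/2}(\EE\|G\|_2^2)^{1/2}+\nu(\log L)^{3/2}\big)+L^{-10}.
\]
\end{lemma}

\begin{proof}
Let $Q$ be the spectral projection of $\EE(G^*G+GG^*)$ to $[L^{-60},\infty)$. Its rank is at most $2L^{70}$, so \eqref{bbh} applies to $QGQ$. For $G_1=G(1-Q)$, Wick's formula and the Cauchy--Schwarz inequality give
\[
\EE\|G_1G_1^*-\EE G_1G_1^*\|_2^2\le2\tr(\EE G_1^*G_1)^2\le2L^{-50}.
\]
Thus $\EE\|G_1\|\le\sigma+L^{-12}$. The same bound holds for $(1-Q)G$. Hence $\EE\|G\|\le C(\sigma+\nu(\log L)^{3/2})+2L^{-12}$. Finally, $\|G\|_*$ is a $2\nu$-Lipschitz function of $W$, and Gaussian concentration completes the proof.
\end{proof}

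We now take $u=\phi_L$ in the definition of $A(y)$. We can write
\begin{equation}\label{kernel}
\phi_L(z)=\eps\int\beta(z-z',z'/L)\,W(dz'),
\end{equation}
where $\beta$ is Schwartz in the first variable and smooth with compact support in the second. Let $d(z)$ be the distance from $z$ to $L$ times the $Z$-support of $\fa$. Gaussian tail bounds on unit squares show that, on an overwhelming event,
\begin{equation}\label{sup}
|\phi_L(z)|\le\eps\log L\,\langle d(z)\rangle^{-10}.
\end{equation}
Let $\phi^g$ be the function obtained by replacing $W$ in \eqref{kernel} with a deterministic $g\in L^2$, and let $A^g$ be the corresponding operator. Then $\|\phi^g\|_{L^2}\le C\eps\|g\|_{L^2}$. The $\xi$-support is bounded away from $0$, so \eqref{hs} gives
\begin{equation}\label{hs2}
\|A_I^g\|_2\le C\|\one_I(y)\phi^g\|_{L^2},\qquad\|A_I\|_2\le C\|\one_I(y)\phi_L\|_{L^2},\qquad\EE\|A_I\|_2^2\le C\lambda^2|I|.
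\end{equation}

Define the second iterated integral
\[
\bA_I=\iint_{y'<y,\ y,y'\in I}A(y)A(y')\,dy'\,dy.
\]

\begin{lemma}\label{cov}
(a) Let $B(y)$ be a deterministic family of operators and $G=\int_IA(y)B(y)\,dy$. Then
\[
\sigma^2\le C\eps^2|I|\sup_I\|B(y)\|^2,\qquad\EE\|G\|_2^2\le C\eps^2\int_I\|B(y)\|_2^2\,dy.
\]

(b) We have $\|\EE\bA_I\|_*\le C\lambda^2|I|/L$.
\end{lemma}

\begin{proof}
For every $\psi\in L^2(\R)$,
\[
\int\big\|\beta((\cdot,y)-z',z'/L)\psi\big\|_{L^2}^2\,dx'\le C\langle y-y'\rangle^{-10}\|\psi\|_{L^2}^2,\qquad z'=(x',y').
\]
By the Cauchy--Schwarz inequality in $x'$ and integration in $y'$, it follows that for any bounded $B$
\begin{equation}\label{corr}
\|\EE\,A(y_1)BA(y_2)\|\le C\eps^2\langle y_1-y_2\rangle^{-4}\|B\|.
\end{equation}
Part (a) follows by expanding $\EE GG^*$ and $\EE G^*G$ and using Schur's test. The operator norm bound in (b) follows too.

For the Hilbert--Schmidt bound, write $y'=y-s$ with $s>0$. Then
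\begin{equation}\label{sigma}
\EE A(y)A(y')=e^{iyD^2}\Sigma(y,s)e^{-iy'D^2},\qquad\Sigma(y,s)=\EE\,\phi_L(y)e^{-isD^2}\phi_L(y').
\end{equation}
The kernel of $\Sigma$ is the covariance $\EE\,\phi_L(x,y)\phi_L(x',y')$ times the Schr\"odinger kernel, whose modulus is $(4\pi s)^{-1/2}$. Hence
\begin{equation}\label{sigma2}
\|\Sigma(y,s)\|_2\le C\eps^2\sqrt L\,s^{-1/2}\langle s\rangle^{-4}.
\end{equation}
Integration in $s$ and $y$ finishes the proof.
\end{proof}

Finally we record a decoupling identity. Let $\bA_I(W_1,W_2)$ be the iterated integral with the noise $W_1$ in the left factor and $W_2$ in the right factor. Let $W'$ be an independent copy of $W$. Then $W_\pm=(W\pm W')/\sqrt2$ are independent white noises, and
\begin{equation}\label{decouple}
\bA_I-\EE\bA_I=\EE_{W'}\big[\bA_I(W_+,W_-)+\bA_I(W_-,W_+)\big].
\end{equation}

\section{Dyadic estimates}\label{dyadic}

In this section we prove \eqref{BIG1}. Fix a compact interval $\mathcal I$. We call $I$ \emph{dyadic} if it is obtained from $L\mathcal I$ by repeated bisection and $|I|>1/2$. Let
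\[
\delta=|I|/L,\qquad\varrho_I=C_0\lambda\delta^{3/8},\qquad E_I=U_I-1-iA_I+\bA_I.
\]

\begin{proposition}\label{rough}
If $C_0$ is large and $\lambda$ is small, depending on $\fa$ and $\mathcal I$, then on an overwhelming event all dyadic $I$ satisfy
\[
\sup_{I'\subset I}\|A_{I'}\|_*\le\varrho_I,\qquad\|\bA_I\|_*\le\varrho_I^2,\qquad\|E_I\|_*\le50\varrho_I^3.
\]
The supremum is over all subintervals. The same bounds hold on this event for all the potentials $s\phi_L$, $0\le s\le1$.
\end{proposition}

\begin{proof}
We start with the first bound. For $G=A_{I'}$ we have $\sigma\le C\lambda(|I'|/L)^{1/2}$ by Lemma \ref{cov}, and $\nu\le C\eps$ by \eqref{hs2}. We apply Lemma \ref{gauss} to the $O(L^2)$ intervals $I'$ that are unions of minimal dyadic intervals. The remaining end pieces have length at most $1$, and contribute $O(\eps\log L)$ by \eqref{sup} and \eqref{hs2}. Since $\delta\ge1/(2L)$, we get
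\begin{equation}\label{first}
\sup_{I'\subset I}\|A_{I'}\|_*\le C\lambda\delta^{1/2}+C\eps(\log L)^{3/2}\le C\lambda\delta^{3/8}.
\end{equation}

For the second bound consider $G=\bA_I(W_1,W_2)$ with independent noises. Condition on a realization of $W_2$ satisfying \eqref{sup} and \eqref{first}. Then $G=\int_IA(y)B(y)\,dy$, where $B(y)$ is the operator $A_{[\inf I,y]}$ for $W_2$. Thus $\|B(y)\|_*\le C\lambda\delta^{3/8}$ and $\|B'(y)\|\le\eps\log L$. By Lemma \ref{cov},
\[
\sigma+L^{-1/2}(\EE\|G\|_2^2)^{1/2}\le C\lambda^2\delta^{7/8}.
\]
To bound $\nu$, divide $I$ into $O(|I|^{1/2})$ intervals $[y_0,y_1]$ of length at most $|I|^{1/2}$. On each of them
\[
\int_{y_0}^{y_1}A^g(y)B(y)\,dy=A^g_{[y_0,y_1]}B(y_0)+\int_{y_0}^{y_1}A^g_{[y,y_1]}B'(y)\,dy.
\]
We use \eqref{hs2} and sum with the Cauchy--Schwarz inequality, obtaining
\[
\nu\le C\eps|I|^{1/4}\big(\lambda\delta^{3/8}+|I|^{1/2}\eps\log L\big)\le C\lambda^2\delta^{3/4}L^{-1/8}\log L.
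\]
Lemma \ref{gauss} now gives $\|G\|_*\le C\lambda^2\delta^{3/4}$ on an overwhelming event.

We insert this into \eqref{decouple}. Since $\EE\|G\|_*^2$ is polynomially bounded in $L$, the exceptional event contributes a random variable with expectation $O(L^{-n})$ for every $n$. Markov's inequality and Lemma \ref{cov} (b) give $\|\bA_I\|_*\le C\lambda^2\delta^{3/4}$ on an overwhelming event. There are $O(L)$ dyadic intervals, so the second bound follows.

The third bound is a deterministic consequence of \eqref{sup} and the first two. We prove it by induction on $|I|$. If $|I|\le1$, then
\[
E_I=-i\int_IU(\sup I,y)A(y)\bA_{[\inf I,y]}\,dy,
\]
so $\|E_I\|_*\le(\eps\log L)^2\varrho_I\le\varrho_I^3$. Otherwise let $I_-<I_+$ be the two halves of $I$. Then $U_I=U_{I_+}U_{I_-}$ and $\bA_I=\bA_{I_+}+\bA_{I_-}+A_{I_+}A_{I_-}$. Multiplying out and using unitarity, we find
\[
\|E_I\|_*\le\|E_{I_+}\|_*+(1+\|E_{I_+}\|)\|E_{I_-}\|_*+3\varrho_I^3\le\big(50\cdot2^{-1/8}+2500\varrho_I^3+3\big)\varrho_I^3.
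\]
This is at most $50\varrho_I^3$ if $\varrho_I\le1/20$.

The last assertion holds because \eqref{sup} and the first two bounds are inherited by $s\phi_L$.
\end{proof}

Choose $\mathcal I$ whose interior contains the $Y$-support of $\fa$. By \eqref{sup}, the part of $\phi_L$ with $y\notin L\mathcal I$ is $O(L^{-5})$ in $\mathcal P$. By \eqref{dyson}, applied to that part,
\begin{equation}\label{tails}
\|S-U_{L\mathcal I}\|_*\le CL^{-5},
\end{equation}
and likewise for $s\phi_L$. Proposition \ref{rough} with $I=L\mathcal I$ now gives \eqref{BIG1}.

\section{Approximation of the scattering operator}\label{approx}

In this section we prove \eqref{BIG2} and \eqref{BIG3}. They follow from the next proposition.

\begin{proposition}\label{member}
Let $\mathcal I$ be a compact interval and let $\lambda$ be small. Then $U_{L\mathcal I}-1\in\fC$. If $\fa$ is a three-beam amplitude and $\mathcal I=\mathcal I_{ij}$ is one of the intervals in \eqref{strips}, then also
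\[
[U_{L\mathcal I},Q_l]\approx0\qquad\text{for }l\notin\{i,j\}.
\]
\end{proposition}

\begin{proof}
Call $B$ \emph{admissible} if $B\in\fC$ and, in the second case, $[B,Q_l]\approx0$ for $l\notin\{i,j\}$. Admissibility is preserved by linear combinations, by approximation as in the definition of $\fC$, and by products of families whose norms are bounded in probability. Let $I=L\mathcal I'$, where $\mathcal I'\subset\mathcal I$ is a fixed interval obtained by bisection. We show in turn that $A_I$, $\EE\bA_I$, $\bA_I$ and $U_{L\mathcal I}-1$ are admissible.

\emph{The operator $A_I$.} By \eqref{hs}, we may replace $\one_I(y)$ with $\chi(y/L)$, where $\chi\in C_c^\infty(\mathcal I')$ is close to $\one_{\mathcal I'}$ in $L^2$. The mean square of the resulting error in $S_2$ is at most $CL\|\chi-\one_{\mathcal I'}\|_{L^2}^2$.

The map $\widehat W\mapsto\eps^{-1}\widehat{\chi\phi_L}$ is a semiclassical pseudodifferential operator in the variable $\zeta$, with parameter $1/L$ and dual variable $Z=iL^{-1}\nabla_\zeta$. Its principal symbol $2\pi\chi(Y)\fa(Z,\zeta)$ is compactly supported in $\{\xi\ne0\}$. Under the change of variables $\zeta=\zeta(a,b)$, the operators $iL^{-1}\partial_a$ and $-iL^{-1}\partial_b$ have symbols $X-2aY$ and $X-2bY$. These are the second coordinates of the points $p,q$ of subsection \ref{count} at $T=0$.

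The calculus is invariant under changes of variables \cite[Chapter 9]{Zw}. So the smoothed operator has kernel $L^{-1/2}\mathcal A\widehat\GG$, where $\mathcal A$ is a semiclassical operator in $(a,b)$, up to a negligible remainder. Its principal symbol is smooth and compactly supported. As a function of $(p,q)$ it equals
\[
2\pi\lambda|2(a-b)|^{-1/2}\chi(Y)\fa(Z,\zeta).
\]
Approximate this symbol in $L^2(dp\,dq)$, with error $\eta$, by a finite sum $\sum g_n(p)g_n'(q)$ with $g_n,g_n'\in C_c^\infty$. Let $\mathcal A'B=\sum\Op(g_n)B\Op(g_n')$. The operator $\mathcal A'$ on kernels has this sum as principal symbol. With the Hilbert--Schmidt norm of operators on $L^2(da\,db)$, we get
\[
\EE\|L^{-1/2}(\mathcal A-\mathcal A')\GG\|_2^2=L^{-1}\|\mathcal A-\mathcal A'\|_{HS}^2\le C\eta^2L+o(L).
\]
Hence $A_I\in\fC$. If $\mathcal I=\mathcal I_{ij}$, the symbol is supported in $(O_i\times O_j)\cup(O_j\times O_i)$. We may then take all $g_n,g_n'$ supported in $O_i\cup O_j$. By \eqref{egorov}, $Q_lA_I\approx A_IQ_l\approx0$ for $l\notin\{i,j\}$.

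\emph{The operator $\EE\bA_I$.} Use \eqref{sigma} with $y=LY$ and with $Y$ and $s>0$ fixed. By \eqref{kernel}, the covariance of $\phi_L$ at $z,z'$ is
\[
\eps^2\int\fa\Big(\frac{z+z'}{2L},\zeta\Big)^2e^{i(z-z')\cdot\zeta}\,d\zeta,
\]
up to an error that is smaller by a factor $O(1/L)$ and has the same decay. The Schr\"odinger kernel depends only on $x-x'$ and $s$. Hence $\eps^{-2}\Sigma(LY,s)\approx\Op(g)$ for some $g\in L^2$ depending on $Y,s$.

By the calculus of section \ref{spaces}, conjugation by $e^{iLYD^2}$ and multiplication by $e^{isD^2}$ preserve this form. The bound \eqref{sigma2} allows us to integrate in $(Y,s)$ by dominated convergence. Since $\eps^2\,dy=\lambda^2\,dY$, we obtain $\EE\bA_I\approx\Op(g)$ for some $g\in L^2$. By \eqref{egorov} this operator commutes with every $Q_l$ modulo $\approx$, so it is admissible.

\emph{The operator $\bA_I$.} Divide $I$ into $n=2^j$ equal consecutive intervals $I_1,\dots,I_n$. Then
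\[
\bA_I=\sum_\alpha\EE\bA_{I_\alpha}+\sum_{\alpha>\alpha'}A_{I_\alpha}A_{I_{\alpha'}}+\sum_\alpha(\bA_{I_\alpha}-\EE\bA_{I_\alpha}).
\]
The first two sums are admissible. For the third we use \eqref{decouple} and Lemma \ref{cov} (a), where $B(y)$ is the operator $A_{[\inf I_\alpha,y]}$ of the independent noise for $y\in I_\alpha$. By \eqref{hs2}, $\EE\|B(y)\|_2^2\le CL/n$. So the third sum has mean square at most $CL/n$ in $S_2$. Letting $n\to\infty$ shows that $\bA_I$ is admissible.

\emph{The operator $U_{L\mathcal I}$.} Divide $L\mathcal I$ into $n=2^j$ equal intervals $I_\alpha$. By Proposition \ref{rough}, $\sum_\alpha\|E_{I_\alpha}\|_*\le Cn^{-1/8}$ on an overwhelming event. Telescoping the ordered product gives
\[
\Big\|U_{L\mathcal I}-\prod_\alpha\big(1+iA_{I_\alpha}-\bA_{I_\alpha}\big)\Big\|_*\le Cn^{-1/8}.
\]
The product minus the identity is admissible. Hence so is $U_{L\mathcal I}-1$.
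\end{proof}

Statement \eqref{BIG2} follows from Proposition \ref{member} and \eqref{tails}.

For \eqref{BIG3}, take $\mathcal I=[-20,0]$ in \eqref{tails} and write $U_{ij}=U_{L\mathcal I_{ij}}$. The order of the strips \eqref{strips} gives $S\approx U_{12}U_{13}U_{24}$. Modulo $\approx$, Proposition \ref{member} shows that $U_{12}$ commutes with $Q_3$. It also shows that $U_{13}$ and $U_{24}$ both commute with $Q_1+Q_3=1-Q_2-Q_4$. Therefore
\[
Q_3SQ_4\approx U_{12}Q_3(Q_1+Q_3)U_{13}U_{24}Q_4\approx U_{12}Q_3U_{13}U_{24}(Q_1+Q_3)Q_4=0.
\]
This proves \eqref{BIG3}, and completes the proofs of Theorems \ref{main1} and \ref{main2}.

\end{document}
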